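\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{theorem}

\def\oM{\overline{\mathcal{M}}}
\def\tM{\widetilde{\mathcal{M}}}
\def\cM{{\mathcal{M}}}
\def\oH{\overline{\mathcal{H}}}
\def\cH{{\mathcal{H}}}
\def\cA{{\mathcal{A}}}
\def\cN{{\mathcal{N}}}
\def\cL{{\mathcal{L}}}
\def\cV{{\mathcal{V}}}
\def\cF{{\mathcal{F}}}
\def\cO{{\mathcal{O}}}
\def\B{{\mathfrak{B}}}
\def\E{\mathbb{E}}
\def\tE{\widetilde{\mathbb{E}}}
\def\Z{\mathbb{Z}}
\def\w{{\mathsf w}}
\def\qed{{\hfill $\Diamond$}}
\def\Aut{{\rm Aut}}
\def\Pic{{\rm Pic}}
\def\Sym{{\rm Sym}}
\def\Proj{{\rm Proj}\,}
\def\ch{{\rm ch}}
\def\RG{{\rm R}\Gamma}
\def\spin{{\rm spin}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
{\theorembodyfont{\rmfamily}
\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}
}

\title{The Verlinde bundle at the critical level\\ and spin strata of holomorphic differentials}
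\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\baselineskip=16pt
\maketitle

\begin{abstract}
We prove closed formulas for the classes in $\oM_{g,n}$ of the even and odd parts of the strata of holomorphic differentials. The formulas come from conformal blocks. The Chern character of the $\mathfrak{sl}_2$ Verlinde bundle can be continued polynomially from large levels to the critical level $-2$, where its leading term is, up to sign, the class of a stratum. The decomposition of the bundle according to spin structures separates the two parities. We realize the continuation by a perfect complex, and bound its support using the Harder-Narasimhan stratification of parabolic bundles.
\end{abstract}

\section{Introduction}

\subsection{Differentials and the Verlinde bundle}
Let $g\geq 2$, and let $\mu=(\mu_1,\ldots,\mu_n)$ be positive integers with sum $|\mu|=2g-2$. The stratum of holomorphic differentials
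$$\cH_g(\mu)=\Big\{[C,x_1,\ldots,x_n]\ :\ \cO_C\Big(\sum \mu_ix_i\Big)\cong\omega_C\Big\}\subset\cM_{g,n}$$
is nonsingular of codimension $g-1$ \cite{Po}. When all $\mu_i$ are even, $\cO_C(\sum\frac{\mu_i}2x_i)$ is a theta characteristic. Its parity splits the stratum into an even part $\cH^+_g(\mu)$ and an odd part $\cH^-_g(\mu)$. Parity and hyperellipticity classify the connected components \cite{KZ}.

The classes of the closures in $\oM_{g,n}$ are known to be tautological. The class $[\oH_g(\mu)]$ can be computed by a recursion of Sauvaget \cite{S}, or extracted recursively from double ramification cycles \cite{FP,HS,BHPSS}. After work in \cite{CSS,W}, Holmes, Politopoulos and Sauvaget \cite{HPS} obtained the corresponding results for $[\oH^\pm_g(\mu)]$. We give here closed formulas for all three classes.

We read $\mu_1,\ldots,\mu_n$ as highest weights of $\mathfrak{sl}_2$, and consider the Verlinde bundle, or bundle of vacua \cite{TUY},
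$$\E^\ell_g(\mu)\to\oM_{g,n}$$
at level $\ell$. Its Chern character was written as a sum over stable graphs by Marian, Oprea, Pandharipande, Pixton and Zvonkine \cite{MOPPZ}. The sum has powers of
$$r=\ell+2$$
in its denominators. We show that it is nevertheless a polynomial in $r$, whose value at $r=0$ begins with $-[\oH_g(\mu)]$. A spin refinement of the sum yields the classes $[\oH_g^\pm(\mu)]$.

Taking the constant term of a graph sum is familiar from Pixton's formula for the double ramification cycle \cite{JPPZ}. Closer to our result is the conjecture of Janda, Pandharipande, Pixton and Zvonkine \cite[Appendix]{PPZ}, which expresses $[\oH_g(\mu)]$ through Witten's $r$-spin class at $r=0$. One formula for Witten's class in \cite{PPZ} has the Verlinde numbers as its vertex factors, and Theorem~\ref{main}(i) below should be seen as a close relative of that conjecture. The conjecture does not address parity, and Witten's class will not be used here.

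The argument has three steps.
\begin{itemize}
\item[(i)] The Verlinde bundles of varying level form a finitely generated module over the algebra of conformal blocks. This rests on the degeneration of Manon \cite{Ma} and on finite generation \cite{BG,MY}. The module defines a perfect complex on $\oM_{g,n}$ at level $-2$. (For the dependence of the first Chern class on the level, see \cite{BGK}.) The spin decomposition of \cite{BHMV,AM} extends over the boundary after a modification of the bundle.
\item[(ii)] The complex is supported on pointed curves carrying a twisted canonical divisor in the sense of \cite{FP}. We use Teleman's weight argument on the unstable strata \cite{T2}. At positive level, the weights tend to $-\infty$ with the instability. At the critical level, they do not depend on it.
\item[(iii)] Along $\cH_g(\mu)$, infinitely many unstable strata contribute to the Euler characteristic of the complex. All contributions but one cancel in pairs.
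\end{itemize}

\subsection{The main result}
We work over $\mathbb C$. A class has degree $d$ if it lies in $H^{2d}(\oM_{g,n},\mathbb Q)$. Let $r=\ell+2$ be divisible by $4$, so that $\ell/2$ is odd. We put
$$c=\frac{3\ell}{r},\qquad \w(\nu)=\frac{\nu(\nu+2)}{4r},\qquad \chi_\nu(x)=\frac{\sin((\nu+1)x)}{\sin x}\,.$$

We define two sums over stable graphs $\Gamma$ of genus $g$ with $n$ legs, an {\em ordinary} sum and, for even $\mu_i$, a {\em spin} sum. The $i$th leg is labeled by $\mu_i$. Each edge $e$ is given a label $\nu_e$, shared by its two halves. In the ordinary sum $\nu_e\in\{0,1,\ldots,\ell\}$, while in the spin sum
$$\nu_e\in\{0,2,4,\ldots,\ell\}\cup\{\ell/2\}.$$

\begin{itemize}
\item[(i)] {\bf Leg factors.} In both sums, the $i$th leg contributes
$$\mathsf{Cont}(i)=\exp(-\w(\mu_i)\,\psi_i).$$

\item[(ii)] {\bf Vertex factors.} In the ordinary sum, a vertex $v$ of genus $g_v$ with adjacent labels $\nu_1,\ldots,\nu_p$ contributes the Verlinde number
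$$\mathsf{Cont}(v)=d_{g_v}(\nu_1,\ldots,\nu_p)=\sum_{j=1}^{r-1}\left(\frac{r}{2\sin^2\frac{\pi j}r}\right)^{g_v-1}\prod_{i=1}^p\chi_{\nu_i}\Big(\frac{\pi j}r\Big).$$
In the spin sum, suppose that $m$ of the half-edges at $v$ are labeled $\ell/2$, and that the remaining labels are $\nu_1,\ldots,\nu_p$. Then $\mathsf{Cont}(v)$ is
\begin{align*}
s_{g_v}(\nu_1,\ldots,\nu_p;m)=\ &\delta_{m,0}\sum_{j=1}^{r/2-1}\left(\frac{r}{4\sin^2\frac{\pi j}r}\right)^{g_v-1}\prod_{i=1}^p\chi_{\nu_i}\Big(\frac{\pi j}r\Big)\\
&+(1+(-1)^m)\,r^{g_v-1}\Big(\frac r2\Big)^{m/2}\prod_{i=1}^p(-1)^{\nu_i/2}.
\end{align*}

\item[(iii)] {\bf Edge factors.} An edge with cotangent classes $\psi'_e,\psi''_e$ contributes
$$\mathsf{Cont}(e)=\frac{1-\exp(-\w_e(\psi'_e+\psi''_e))}{\psi'_e+\psi''_e}.$$
Here $\w_e=\w(\nu_e)$, with one exception: for a non-separating edge in the spin sum, $\w_e=\w(\min(\nu_e,\ell-\nu_e))$.
\end{itemize}
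We write $\Omega^r_g(\mu)$ and $\Omega^{r,\spin}_g(\mu)$ for the ordinary and spin versions of the class
$$\exp\Big(-\frac c2\lambda_1\Big)\sum_{\Gamma,\nu}\frac1{|\Aut(\Gamma)|}(\iota_\Gamma)_\star\Big(\prod_i\mathsf{Cont}(i)\prod_v\mathsf{Cont}(v)\prod_e\mathsf{Cont}(e)\Big),$$
where $\iota_\Gamma$ is the gluing map. The theorem of \cite{MOPPZ}, for $\mathfrak{sl}_2$, is the equality
\begin{equation}\label{moppz}
\ch\,\E^\ell_g(\mu)=\Omega^r_g(\mu).
\end{equation}

We say that a class is {\em polynomial in $r$} if it agrees with a polynomial for all large multiples $r$ of some positive integer. Its value at $r=0$ is the constant term of this polynomial.

\begin{theorem}\label{main}
Let $g\geq2$, and let $\mu_1,\ldots,\mu_n$ be positive integers with sum $2g-2$.
\begin{itemize}
\item[(i)] The class $\Omega^r_g(\mu)$ is polynomial in $r$, and
$$\Omega^r_g(\mu)\Big|_{r=0}=-[\oH_g(\mu)]+\text{terms of degree at least }g.$$
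\item[(ii)] If all $\mu_i$ are even, then $\Omega^{r,\spin}_g(\mu)$ is polynomial in $r$, and
$$\frac12\Big(\Omega^r_g(\mu)\pm\Omega^{r,\spin}_g(\mu)\Big)\Big|_{r=0}=-[\oH^\pm_g(\mu)]+\text{terms of degree at least }g.$$
\end{itemize}
\end{theorem}

For other weights, the same argument produces tautological relations.

\begin{theorem}\label{relations}
Let $g\geq2$ and $n\geq0$. For any integers $\mu_i\geq0$, the class $\Omega^r_g(\mu)$ is polynomial in $r$. If $|\mu|<2g-2$, its value at $r=0$ vanishes in every degree.
\end{theorem}

The vertex factors are signed counts of lattice points in polytopes depending on $r$. Hence the coefficient of each decorated graph is a Laurent polynomial in $r$, for $r$ large and divisible, and the constant terms can be taken graph by graph.

\begin{example}
Let $g=2$. Without markings, the degree $1$ part of $\Omega_2^r$ has constant term
$$-\frac12\lambda_1+\frac1{20}\delta_0+\frac1{10}\delta_1.$$
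Theorem~\ref{relations} therefore gives Mumford's relation $10\lambda_1=\delta_0+2\delta_1$.

Next take $\mu=(2)$. The rank is $r(r-1)(r-3)/2$. With $b=\nu_e+1$, the coefficients of $\delta_0$ and $\delta_1$ in $\Omega_2^r(2)$ are
$$\sum_{0<b<r}\frac{b^2-1}{4r}\big(3b(r-b)-2r\big)\qquad\text{and}\qquad\sum_{0<b<r,\ b\text{ odd}}\frac{b^2-1}{4r}\cdot3(r-b)^2.$$
At $r=0$, we find in degree $1$
$$-3\psi_1+\frac92\lambda_1-\frac7{20}\delta_0+\frac3{10}\delta_1=-(3\psi_1-\lambda_1-\delta_1),$$
the negative of the Weierstrass divisor. The spin sum gives the same four coefficients with opposite signs, in agreement with the fact that $\cH_2(2)$ is odd.
\end{example}

In Section~\ref{smooth}, we restrict the formulas to smooth curves and test them in genus~$3$.

\section{Modules of conformal blocks}

\subsection{Definitions}\label{defs}
Let $\mathsf H^k_\nu$ be the integrable $\widehat{\mathfrak{sl}}_2$-module of level $k$ and highest weight $\nu$, graded by the non-negative integers. Conformal blocks are functionals on tensor products of such modules. The inclusions $\mathsf H^{k+k'}_{\nu+\nu'}\subset\mathsf H^k_\nu\otimes\mathsf H^{k'}_{\nu'}$ define a commutative and associative product \cite{Ma}
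$$\E^k_g(\mu)\otimes\E_g^{k'}(\mu')\to\E_g^{k+k'}(\mu+\mu').$$
Fix any $\mu_i\geq0$, and let $\E^k_g(\mu)=0$ if $k<\max\mu_i$. We obtain on $\oM_{g,n}$ a graded algebra and a graded module
$$\cA=\bigoplus_{k\in4\Z_{\geq0}}\E^k_g(0,\ldots,0),\qquad\cN=\bigoplus_{r\in4\Z_{>0}}\E^{r-2}_g(\mu).$$
The module is graded by $r$, so that degree $0$ corresponds to the critical level.

Let $C$ be a stable pointed curve with dual graph $\Gamma$. We write $C_v$ for the components of its normalization, and $y_h$ for the preimages of the nodes. The index $h$ runs over the halves of the edges, and never over the legs. A quantity attached to an edge is also attached to its two halves. Let $\B_v$ be the stack of $SL_2$-bundles $E$ on $C_v$ with a line $E_h\subset E_{y_h}$ for each $h$ at $v$, and let $\B=\prod_v\B_v$. On $\B$ we have the bundles
$$\cL=\bigotimes_v\det\RG(C_v,E)^{-1},\qquad\cL_{k,\nu}=\cL^k\otimes\bigotimes_hE_h^{-\nu_h},\qquad\cV=\bigotimes_i\Sym^{\mu_i}E_{x_i},$$
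for $k\in\Z$ and $\nu\in\Z^{E(\Gamma)}$. We use the following two results.
\begin{itemize}
\item[(A)] If $0\leq\nu_e,\mu_i\leq k$, then $H^0(\B,\cL_{k,\nu}\otimes\cV)$ is the tensor product of the spaces of level $k$ conformal blocks on the curves $C_v$, and the higher cohomology vanishes \cite{Pa,LS,T1}. The identification holds in families and respects products.
\item[(B)] On a smooth pointed curve, the algebra of conformal blocks, summed over all levels and all weights, is finitely generated \cite{MY}.
\end{itemize}

\subsection{Sewing}\label{sewing}
We recall the structure of the Verlinde bundle near $C$ from \cite{TUY}; see also \cite{BK}. Let $t_e$ be the smoothing parameters. A level $k$ block $u$ on the normalization, with weights $\nu_e$ at the nodes, gives a local section $u_t$ of $\E^k_g(\mu)$. It is obtained by inserting at each node the canonical element of the completed tensor square of $\mathsf H^k_{\nu_e}$, with its degree $d$ term multiplied by $t_e^d$. The result is a local decomposition
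$$\E^k_g(\mu)=\bigoplus_\nu\E^{k,\nu}.$$
The section $\prod_et_e^{\w(\nu_e)}\cdot u_t$ is projectively flat when $u$ is, where $\w$ is computed at level $k$. Over the smooth curves, this is the decomposition of the modular functor along the vanishing cycles. In particular, it does not depend on coordinates.

\begin{lemma}\label{product}
Let $u,u'$ have levels $k,k'$ and weights $\nu,\nu'$ at the nodes. Then
$$u_t\cdot u'_t=\sum_{\nu'',\,d}\ \prod_et_e^{d_e}\cdot m_{\nu'',d}(u,u')_t\,,$$
where $m_{\nu'',d}(u,u')$ is a block of level $k+k'$ and weights $\nu''$ on the normalization. Only terms with
$$d_e\geq0,\qquad\nu''_e\leq\nu_e+\nu'_e+2d_e,\qquad\nu''_e\equiv\nu_e+\nu'_e\mod2$$
occur, and $m_{\nu+\nu',0}(u,u')=u\cdot u'$.
\end{lemma}

\paragraph{Proof.} At each node, decompose
$$\mathsf H^k_\nu\otimes\mathsf H^{k'}_{\nu'}=\bigoplus_{\nu'',d}\mathsf H^{k+k'}_{\nu''}\otimes U_{\nu'',d}\,,$$
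where $U_{\nu'',d}$ is the space of highest weight vectors of weight $\nu''$ and degree $d$. The decomposition is orthogonal for the invariant pairing. The product of the two canonical elements is thus the sum of the canonical elements of the summands, multiplied by $t^d$. Contracting $u\otimes u'$ with the canonical elements of the spaces $U_{\nu'',d}$ defines $m_{\nu'',d}$. All weights in degree $d$ of the tensor product are at most $\nu+\nu'+2d$ and have the parity of $\nu+\nu'$. Finally, $U_{\nu+\nu',0}$ is spanned by the product of the two highest weight vectors. \qed

\subsection{The spin decomposition}\label{spinsection}
In this subsection, the level $k$ and all $\mu_i$ are even. For a simple closed curve $\gamma$ on a smooth pointed curve, let $Z_\gamma$ act by $(-1)^\nu$ on the summand with label $\nu$ along $\gamma$. It is a flat involution of the Verlinde bundle over Teichm\"uller space. By the parity condition in Lemma~\ref{product} and analytic continuation,
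\begin{equation}\label{mult}
Z_\gamma(u\cdot u')=Z_\gamma(u)\cdot Z_\gamma(u').
\end{equation}

The modular functor of conformal blocks is isomorphic to that of Reshetikhin and Turaev \cite{AU}. Under the isomorphism, $Z_\gamma$ is the curve operator of the invertible object of highest weight $k$. For this object, a contractible loop has value $1$, the two smoothings of a crossing agree, and the crossing is $(-1)^{k/2}$ times either smoothing. These rules have the following consequences, as in \cite[\S7]{BHMV}.
\begin{itemize}
\item[--] The product of the $Z_\gamma$ over the components of a multicurve depends only on its class $\beta$ in the homology $\Lambda=H_1(C,\Z/2)$ of the closed surface. We denote it by $Z_\beta$.
\item[--] We have $Z_\beta Z_{\beta'}=(-1)^{\frac k2\,\beta\cdot\beta'}Z_{\beta+\beta'}$.
\item[--] The operator $Z_\beta$ changes the label $\nu$ along $\gamma$ to $k-\nu$ if $\beta\cdot\gamma=1$, and preserves it otherwise.
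\end{itemize}
At level $\ell\equiv2\bmod4$, the joint eigenvalues of the $Z_\beta$ are therefore of the form $(-1)^{q(\beta)}$, with $q$ a quadratic refinement of the intersection form on $\Lambda$. Such forms correspond to theta characteristics, and the Arf invariant corresponds to the parity \cite{J}. Since $\sum_\beta(-1)^{q(\beta)}=2^g(-1)^{{\rm Arf}(q)}$, the operator
$$\mathsf P=2^{-g}\sum_{\beta\in\Lambda}Z_\beta$$
acts by $+1$ on the even eigenspaces and by $-1$ on the odd ones.

The operators $Z_\beta$ have poles along the boundary. Let $\tM\to\oM_{g,n}$ be the stack obtained by adjoining a square root of each smoothing parameter. It is smooth and proper, it has the same rational cohomology as $\oM_{g,n}$, and $\Lambda$ extends over it as a local system. Near a stable curve, let $S(\beta)$ be the set of edges whose vanishing cycles have odd intersection with $\beta$. These sets are exactly the mod $2$ cycles of $\Gamma$. Since $Z_\beta$ is flat and $\w(\nu)-\w(k-\nu)=(2\nu-k)/4$, the description of the flat sections in Section~\ref{sewing} gives
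$$Z_\beta\,\E^k_g(\mu)=\bigoplus_\nu\ \prod_{e\in S(\beta)}t_e^{(2\nu_e-k)/4}\cdot\E^{k,\nu}.$$
We define on $\tM$ the modified bundle
\begin{equation}\label{modified}
\tE^k_g(\mu)=\bigcap_{\beta\in\Lambda}Z_\beta\,\E^k_g(\mu)=\bigoplus_\nu\ \prod_et_e^{\varphi_e(k,\nu)}\cdot\E^{k,\nu}.
\end{equation}
Here $\varphi_e(k,\nu)=\max(0,(2\nu_e-k)/4)$ if $e$ is non-separating, and $\varphi_e=0$ otherwise. By \eqref{mult}, the modified bundles form an algebra $\widetilde\cA$ and a module $\widetilde\cN$. They are preserved by all $Z_\beta$, and $\mathsf P$ splits $\tE^\ell_g(\mu)$ into eigenbundles $\tE^+\oplus\tE^-$.

\begin{lemma}\label{trace}
Let ${\rm pr}_\nu$ be the projection to the summand $\E^{\ell,\nu}$ attached to a labeling $\nu$ of $\Gamma$. Then ${\rm Tr}(\mathsf P\,{\rm pr}_\nu)$ vanishes unless each $\nu_e$ is even or equal to $\ell/2$. In that case, it is the product of the spin vertex factors.
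\end{lemma}

\paragraph{Proof.} We first reduce to pants decompositions. Consider the $r/2+1$ symbols
$$x=\pi j/r\quad(0<j<r/2),\qquad x=\pm\,,$$
with masses $\theta_x=\frac4r\sin^2x$ and $\theta_\pm=\frac1r$. For even $\nu$, set $\chi_\nu(\pm)=(-1)^{\nu/2}$. In this paragraph only, let $\chi_{\ell/2}$ equal $\pm\sqrt{r/2}$ at $\pm$ and $0$ elsewhere. Then $s_g=\sum_x\theta_x^{1-g}\prod\chi_\nu(x)$. The $r/2+1$ functions $\chi_\nu$ are an orthonormal basis for the measure $\theta$, so the numbers $s_g$ satisfy the gluing rules of a topological field theory. We may thus assume that $\Gamma$ is trivalent with vertices of genus $0$. The vertex factor is then the fusion coefficient if all three labels are even, is $(-1)^{\nu/2}$ for the labels $(\ell/2,\ell/2,\nu)$ with $\nu$ even, and is $0$ otherwise.

If $\E^{\ell,\nu}=0$, both sides vanish. Otherwise $\E^{\ell,\nu}$ is a line. Let $A\subset\Lambda$ be the subgroup of those $\beta$ for which all edges of $S(\beta)$ are labeled $\ell/2$. For $\beta\in A$, the operator $Z_\beta$ acts on the line by a sign $\zeta(\beta)$, and the other $Z_\beta$ move it to different summands. Hence
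$${\rm Tr}(\mathsf P\,{\rm pr}_\nu)=2^{-g}\sum_{\beta\in A}\zeta(\beta).$$
The vanishing cycles $\gamma_e$ span a subgroup of $A$ of order $2^g$, which is the kernel of $\beta\mapsto S(\beta)$. Moreover, $\zeta(\beta+\gamma_e)=(-1)^{\beta\cdot\gamma_e+\nu_e}\zeta(\beta)$. The sum over a coset of this subgroup therefore vanishes unless $S(\beta)$ is the set $O$ of edges with odd labels. So the trace is zero unless all odd labels equal $\ell/2$, and it is then $\zeta(\beta)$ for any $\beta$ with $S(\beta)=O$.

The set $O$ is a disjoint union of circuits. The pants along one circuit form a genus $1$ surface with even boundary labels $\nu_1,\ldots,\nu_p$. Let $\gamma$ be a curve running once around the circuit. We must show $\zeta(\gamma)=\prod(-1)^{\nu_i/2}$. On the blocks of the genus $1$ surface, $Z_\gamma$ preserves only the summand with all interior labels $\ell/2$, so its trace is $\zeta(\gamma)$. Cutting along $\gamma$ instead, the Verlinde formula evaluates the same trace as
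$$\sum_{b=0}^\ell(-1)^bd_0(b,b,\nu_1,\ldots,\nu_p)=\prod_i\chi_{\nu_i}(\pi/2)=\prod_i(-1)^{\nu_i/2}.$$
\qed

\begin{proposition}\label{spinch}
We have $\ch\,\tE^+-\ch\,\tE^-=\Omega_g^{r,\spin}(\mu)$.
\end{proposition}

\paragraph{Proof.} We compute the Chern character from residues, in the spirit of \cite[Appendix B]{EV}. By a partition of unity, the projective connection lifts to a logarithmic connection $D$ on $\E^\ell_g(\mu)$ with smooth scalar curvature and with residue $-\w(\nu_e)$ on $\E^{\ell,\nu}$ along $t_e=0$. Let $\vartheta$ be its normalized curvature form. By \eqref{modified}, the residue of $D$ on $\tE^\ell_g(\mu)$ is $-R_e$, where $R_e$ acts on each summand by the number $\w_e$ of the spin sum. The endomorphisms $R_e$ are flat, are defined near the corresponding branches of the boundary, and commute with each other and with $\mathsf P$.

Choose $1$-forms $\sigma_e$ supported near these branches, with $\sigma_e-dt_e/t_e$ smooth. Then $D+\sum R_e\sigma_e$ is a smooth connection commuting with $\mathsf P$. Its normalized curvature is $\vartheta+\sum R_e\tau_e$, where $\tau_e$ is a Thom form of the branch. Therefore $\ch\,\tE^+-\ch\,\tE^-$ is represented by
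$$\exp(\vartheta)\cdot{\rm Tr}\Big(\mathsf P\prod_e\big(1+(\exp(R_e\tau_e)-1)\big)\Big).$$
Expanding the product gives a sum over stable graphs. The normal bundle of a branch has class $-\psi'_e-\psi''_e$, so $\exp(\w_e\tau_e)-1$ represents the pushforward of $\mathsf{Cont}(e)$. The vertex factors are supplied by Lemma~\ref{trace}.

The same calculation applies to $\E_g^\ell(\mu)$ with the identity in place of $\mathsf P$. Comparing it with \eqref{moppz} in degree $1$ gives $[\vartheta]=-\frac c2\lambda_1-\sum\w(\mu_i)\psi_i$. \qed

\subsection{Degeneration}
We now describe the fibers of $\cN$ and $\widetilde\cN$ at a stable curve $C$. A {\em box} is a product $Q=\prod_e[b_e,b'_e]$ in which each factor is $[0,1]$, $[0,\frac12]$ or $[\frac12,1]$. We attach to it the algebra and the module
$$A_Q=\bigoplus_{k\in4\Z_{\geq0},\ \nu\in kQ}H^0(\B,\cL_{k,\nu}),\qquad N_Q=\bigoplus_{r,\,a}H^0(\B,\cL_{r-2,\,a-1}\otimes\cV).$$
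Here $a-1=(a_e-1)_e$. The second sum runs over $r\in4\Z_{>0}$ with $r-2\geq\max\mu_i$, and over
$$b_er<a_e<b'_er,$$
except that $a_e=r/2$ is also allowed when $b'_e=\frac12$.

\begin{lemma}\label{degeneration}
Let $(A,N)$ be the fiber at $C$ of $(\cA,\cN)$ or of $(\widetilde\cA,\widetilde\cN)$. There are compatible filtrations of $A$ and $N$, and a finite collection of boxes $Q$, with the following properties. The algebra ${\rm gr}\,A$ is spanned by subalgebras $A_Q$, each of which is also a quotient of ${\rm gr}\,A$. The module ${\rm gr}\,N$ is an iterated extension of the modules $N_Q$.
\end{lemma}

\paragraph{Proof.} In the first case, we filter by $\sum\nu_e$, following \cite{Ma}. By Lemma~\ref{product} at $t=0$ and (A), we obtain $A_Q$ and $N_Q$ for the unit cube $Q$.

In the second case, we filter by $\sum\bar\nu_e$, where at level $k$ we set $\bar\nu_e=\min(\nu_e,k-\nu_e)$ for non-separating edges and $\bar\nu_e=\nu_e$ otherwise. Separating edges behave as before. Consider a non-separating edge, and drop it from the notation. A term of Lemma~\ref{product} survives in the fiber only if
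$$\varphi(k,\nu)+\varphi(k',\nu')+d=\varphi(k+k',\nu'').$$
If $\nu''\leq(k+k')/2$, this forces $d=0$, $\nu\leq k/2$ and $\nu'\leq k'/2$, so $\bar\nu''\leq\bar\nu+\bar\nu'$. If $\nu''>(k+k')/2$, it forces $\nu\geq k/2$, $\nu'\geq k'/2$ and $\nu''=\nu+\nu'+2d$, so $\bar\nu''=\bar\nu+\bar\nu'-2d$.

Thus the filtration is multiplicative. The associated graded product is zero if $\nu_e-k/2$ and $\nu'_e-k'/2$ have strictly opposite signs for some non-separating edge, and is the product on the normalization otherwise. We take the boxes obtained by halving the unit cube in each non-separating direction. In ${\rm gr}\,N$, each condition $\nu_e>\ell/2$ defines a submodule. With $a_e=\nu_e+1$, the condition reads $a_e>r/2$. The successive quotients by these submodules are the $N_Q$. \qed

\begin{lemma}\label{fg}
The algebras $\cA$ and $\widetilde\cA$ are finitely generated, and so are the modules $\cN$ and $\widetilde\cN$.
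\end{lemma}

\paragraph{Proof.} By Nakayama's lemma, it is enough to bound the degrees of generators of the fibers uniformly. By Lemma~\ref{degeneration}, it is enough to do so for $A_Q$ and $N_Q$. Both sit in the tensor product of the algebras (B) of the curves $C_v$. The module $N_Q$ is cut out by linear conditions on the multidegree, and $A_Q$ by the corresponding homogeneous conditions. Gordan's lemma then gives a bound in terms of the degrees of generators in (B).

It remains to see that (B) is uniform in a family of smooth curves. Let $R$ be the sheaf of algebras in (B) over an irreducible base. By Noetherian induction, we may shrink the base. Applying (B) to the geometric generic fiber, we find a finitely generated subalgebra $R'\subset R$ which equals $R$ generically. We may assume that $R'$ is flat with integral fibers. Choose a transcendence basis of the generic fiber among the generators of $R'$. By (A), its elements are functions on a torus bundle over the relative stack of parabolic bundles. By the Jacobian criterion, they remain algebraically independent in $R_z$ for $z$ in a dense open set. For such $z$, the map $R'_z\to R_z$ is injective. It is then bijective, since the Hilbert functions agree. \qed

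\subsection{Continuation in the level}\label{continuation}
Let $\pi:\Proj\cA\to\oM_{g,n}$ be the projection. For $r\in4\Z$, let $K_r$ be the derived pushforward under $\pi$ of the sheaf associated with the shifted module $\cN(r)$. By Lemma~\ref{fg}, $\pi$ is projective and the sheaf is coherent. It is flat over the base, since the graded pieces of $\cN$ are vector bundles. Hence $K_r$ is a perfect complex whose formation commutes with base change, and
$$K_r=\E_g^{r-2}(\mu)\qquad\text{for }r\gg0.$$

For even $\mu_i$, we define $\widetilde K_r$ on $\tM$ in the same way. The algebra $\widetilde\cA$ is finite over its subalgebra of $\Lambda$-invariants, so we may use the latter to compute $\widetilde K_r$. By \eqref{mult}, $\mathsf P$ is linear over the invariants. Thus
$$\widetilde K_r=K_r^+\oplus K_r^-,\qquad K_r^\pm=\tE^\pm\quad\text{for }r\gg0.$$
Over $\cM_{g,n}$, we have $\widetilde K_r=K_r$.

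\begin{proposition}\label{poly}
The classes $\Omega^r_g(\mu)$ and $\Omega_g^{r,\spin}(\mu)$ are polynomial in $r$. Their values at $r=0$ are $\ch\,K_0$ and $\ch\,K_0^+-\ch\,K_0^-$ respectively.
\end{proposition}

\paragraph{Proof.} Choose $m$ such that $\bigoplus_j\cA_{jm}$ is generated by $\cA_m$. The Koszul complex of the surjection $\pi^\star\cA_m\to\cO(m)$ gives
$$\sum_i(-1)^i\,\ch(\wedge^i\cA_m)\cdot\ch\,K_{r-im}=0\qquad\text{for all }r\in m\Z.$$
The characteristic polynomial of this recurrence is a power of $z-1$ modulo nilpotents, so it divides a power of $z-1$. Hence $\ch\,K_r$ is given by a single polynomial on all of $m\Z$. The same holds for $K_r^\pm$. We conclude by \eqref{moppz} and Proposition~\ref{spinch}. \qed

\section{Cohomology at the critical level}

Our aim in this section is the following result.

\begin{proposition}\label{support}
If $|\mu|<2g-2$, then $K_0=0$. If $|\mu|=2g-2$ and $C$ lies in the support of $K_0$ or $\widetilde K_0$, there are integers $o_h$ such that $o_h+o_{h'}=-2$ for every edge $\{h,h'\}$, and
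\begin{equation}\label{twisted}
\omega_{C_v}\cong\cO_{C_v}\Big(\sum_{i\text{ at }v}\mu_ix_i+\sum_{h\text{ at }v}o_hy_h\Big)\qquad\text{for every vertex }v.
\end{equation}
\end{proposition}

For $a\in\Z^{E(\Gamma)}$, we consider on $\B$ the bundle
$$\cF_a=\cL_{-2,\,a-1}\otimes\cV.$$
It is an external product of bundles $\cF_{a,v}$ on the stacks $\B_v$.

\subsection{A single component}
We fix a vertex $v$. In this subsection, $i$ and $h$ run over the legs and half-edges at $v$.

\begin{lemma}\label{whole}
We have $\RG(\B_v,\cF_{a,v})=0$.
\end{lemma}

\paragraph{Proof.} We use uniformization, as in \cite{T1}. Choose an unmarked point $p\in C_v$, and let ${\rm Gr}$ be the affine Grassmannian at $p$. The map
$${\rm Gr}\times\prod_h\mathbb P^1\to\B_v$$
is an \'etale locally trivial torsor under the ind-affine group $SL_2(C_v\setminus p)$ \cite{LS}. The pullback of $\cF_{a,v}$ is the external product of $\cL^{-2}$ with a bundle on $\prod\mathbb P^1$. Now ${\rm Gr}$ is an increasing union of Schubert varieties, which have rational singularities \cite{Ku} and on which $\cL$ is ample. By Kodaira vanishing, $\cL^{-2}$ has cohomology only in the top degree on each of them. In each fixed degree, the inverse system of cohomology groups is thus eventually zero. The same is true after taking a product with an ind-affine scheme. All terms of the descent spectral sequence therefore vanish. \qed

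\medskip

A line subbundle $L\subset E$ has {\em type} $\tau=(d,\epsilon)$, where $d=\deg L$, and where $\epsilon_h=1$ if $L_{y_h}=E_h$ and $\epsilon_h=-1$ otherwise. Let $p_\tau$ be the number of $h$ with $\epsilon_h=1$. For parabolic weights $\alpha\in[0,1]^{E(\Gamma)}$, the subbundle is destabilizing when $\alpha$ lies in
$$U_\tau=\Big\{\alpha\ :\ 2d+\sum_h\epsilon_h\alpha_h>0\Big\}.$$
We consider only types for which $U_\tau$ meets the unit cube, so that $2d+p_\tau>0$. For given $\alpha$, a destabilizing subbundle is unique. The complement of the $\alpha$-semistable locus $\B_v^\alpha$ is the disjoint union of the Harder-Narasimhan strata $S_\tau$ with $\alpha\in U_\tau$. Here $S_\tau$ is the stack of all parabolic bundles with a subbundle of type $\tau$. It is smooth and locally closed in $\B_v$, and {\em does not depend on $\alpha$}. Its normal bundle is
$$\mathsf N=H^1\Big(C_v,\ L^{-2}\Big(-\sum_{\epsilon_h=1}y_h\Big)\Big),\qquad\text{of rank }c_\tau=2d+p_\tau+g_v-1.$$
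Let $W_\tau$ be the local cohomology complex of $\cF_{a,v}$ along $S_\tau$, and set
$$M_\tau=\omega_{C_v}^{-1}\Big(\sum_i\mu_ix_i-\sum_h(\epsilon_ha_h+1)\,y_h\Big).$$

\begin{lemma}\label{stratum}
If $\deg M_\tau<0$, then $W_\tau=0$. If $\deg M_\tau=0$, then
$$W_\tau\cong\RG\big(\Pic^d(C_v),\langle L,M_\tau\rangle\big)[-c_\tau],$$
where $\langle\ ,\ \rangle$ is the Deligne pairing. In this case, $W_\tau=0$ unless $M_\tau$ is trivial.
\end{lemma}

\paragraph{Proof.} The complex $W_\tau[c_\tau]$ has an exhaustive increasing filtration with quotients
$$\RG(S_\tau,\ \cF_{a,v}\otimes\det\mathsf N\otimes\Sym^j\mathsf N),\qquad j\geq0.$$
We push forward to the Picard stack by the map which remembers $L$, and grade by the weight of the scalar automorphisms of $L$. Only weight $0$ has cohomology. Over the Picard stack, $S_\tau$ is the vector bundle stack of the complex $\RG(L^2(-\sum_{\epsilon_h=-1}y_h))[1]$, which has weight $2$. So the pushforward of $\cO_{S_\tau}$ is $\cO$ plus terms of negative weight. The bundle $\mathsf N$ has weight $-2$. The bundle $\Sym^{\mu_i}E_{x_i}$ is filtered by powers of $L_{x_i}$, the highest being $L_{x_i}^{\mu_i}$. The part of highest weight is therefore the line bundle
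$$\cL^{-2}\otimes\det\mathsf N\otimes\bigotimes_iL_{x_i}^{\mu_i}\otimes\bigotimes_hL_{y_h}^{\epsilon_h(1-a_h)}.$$
Up to constant lines, the standard identities for the determinant of cohomology give
$$\cL^{-2}=\langle L,L\rangle^2,\qquad\det\mathsf N=\langle L,L\rangle^{-2}\otimes\langle L,\omega_{C_v}\rangle^{-1}\otimes\bigotimes_hL_{y_h}^{-1-\epsilon_h}.$$
The factors $\langle L,L\rangle$ cancel; this is where the level $-2$ is used. What remains is $\langle L,M_\tau\rangle$, of weight $\deg M_\tau$, and the first two claims follow. For $\deg M_\tau=0$, the line bundle $\langle L,M_\tau\rangle$ on $\Pic^d(C_v)$ is the one corresponding to $M_\tau$ under autoduality. It has no cohomology unless it is trivial \cite{Mu}. \qed

\subsection{Variation of the weights}
We fix a box $Q$. Let $X=\Proj A_Q$, and let $\mathcal G$ be the sheaf associated with $N_Q$. The multigrading splits its cohomology as
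$$\RG(X,\mathcal G)=\bigoplus_{a\in\Z^{E(\Gamma)}}\RG(X,\mathcal G)_a.$$

A homogeneous element $f\in A_Q$ of degree $(k,\nu)$, with $k>0$, has {\em slope} $\nu/k\in Q$. It defines open sets $X_f\subset X$ and $\B_f\subset\B$. For rational $\alpha\in Q$, let $X^\alpha$ be the union of the $X_f$ with $f$ of slope $\alpha$. The union of the corresponding $\B_f$ is the semistable locus $\B^\alpha=\prod\B_v^\alpha$; see \cite{Pa} and \cite[\S9]{T2}. (The weight $\alpha_h=0$ amounts to forgetting the line $E_h$, and $\alpha_h=1$ to a Hecke modification along it.)

Fix finitely many homogeneous generators of $A_Q$. For $x\in X$, let $P_x$ be the convex hull of the slopes of the generators which do not vanish at $x$. Then $x\in X^\alpha$ if and only if $\alpha\in P_x$. We decompose $Q$ into a rational polyhedral complex for which all $P_x$ and all $U_\tau\cap Q$ are unions of open cells. The loci $X^\alpha$ and $\B^\alpha$ depend only on the open cell $\sigma$ containing $\alpha$, and we denote them by $X^\sigma$ and $\B^\sigma$. They become larger when $\sigma$ is replaced by a face.

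Let $Q_a\subset Q$ be the set of $\alpha$ such that $(r,\,a+r\alpha)$ satisfies the inequalities defining $N_Q$ for all large $r$. It is a product of intervals $I_e$, it is convex and open in $Q$, and
\begin{equation}\label{intervals}
I_e=[b_e,b'_e)\ \text{ if }a_e>0,\qquad I_e=(b_e,b'_e]\ \text{ if }a_e<0.
\end{equation}

\begin{lemma}\label{cells}
The complex $\RG(X,\mathcal G)_a$ is the total complex of
$$\bigoplus_{\sigma\subset Q_a}\RG(\B^\sigma,\cF_a)[-\dim\sigma],$$
with the cellular differential given by restriction.
\end{lemma}

\paragraph{Proof.} The cells with $x\in X^\sigma$ make up the contractible polytope $P_x$. Hence the constant sheaves on the $X^\sigma$, extended by zero and joined by the cellular boundary maps, resolve the constant sheaf on $X$. It follows that $\RG(X,\mathcal G)$ is the total complex of $\bigoplus_\sigma\RG(X^\sigma,\mathcal G)[-\dim\sigma]$.

Let $f$ have degree $(k,\nu)$. Then $H^0(X_f,\mathcal G)_a$ is the direct limit over $j$ of the pieces of $N_Q$ of degree $(jk,\,a+j\nu)$. If the slope of $f$ is not in $Q_a$, the limit is zero. Otherwise, by (A), it is
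$$\varinjlim_j\RG(\B,\cF_a\otimes\cL_{k,\nu}^j)=\RG(\B_f,\cF_a).$$
We may pass to the limit because, in each degree, the cohomology of vector bundles on $\B$ is computed on a fixed quasi-compact open substack.

In particular, the cells outside $Q_a$ do not contribute. For each cell $\sigma\subset Q_a$, choose finitely many $f$ with slope in $\sigma$ whose open sets cover both $X^\sigma$ and $\B^\sigma$. Form the \v Cech complexes of $X^\sigma$ and $\B^\sigma$ using the elements chosen for all cells whose closure contains $\sigma$. Since $Q_a$ is convex and open in $Q$, all products of these elements have slope in $Q_a$. The two \v Cech complexes therefore coincide, compatibly with restriction. \qed

\subsection{Proof of Proposition \ref{support}}
Assume $|\mu|\leq2g-2$, and suppose that the derived fiber of $K_0$ or $\widetilde K_0$ at $C$ is non-zero. We apply semicontinuity to the Rees families of Lemma~\ref{degeneration}, and find a box $Q$ and a vector $a$ with $\RG(X,\mathcal G)_a\neq0$.

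By the K\"unneth formula, $\RG(\B^\sigma,\cF_a)$ is the tensor product of the complexes $\RG(\B_v^\sigma,\cF_{a,v})$. By Lemma~\ref{whole}, each factor is the local cohomology along the $\sigma$-unstable locus, shifted by $1$.

Order the types lexicographically by $(d,p_\tau)$. Under specialization, a destabilizing subbundle either remains a subbundle and keeps its incidences, or acquires $m>0$ zeros. In the second case, its saturation has degree $d+m$ and loses at most $m$ incidences. Since $0\leq\alpha_h\leq1$, it is destabilizing in both cases. Thus the union of the $\sigma$-unstable strata beyond a given point of the order is closed. The order does not depend on $\sigma$, so we obtain filtrations of $\RG(\B_v^\sigma,\cF_{a,v})$ which are compatible with restriction. The graded pieces are the $W_\tau[1]$ with $\sigma\subset U_\tau$, and restriction acts on them by the identity. The filtrations are finite in each cohomological degree, as $c_\tau\to\infty$.

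The complex of Lemma~\ref{cells} is consequently filtered, and the cohomology of the graded pieces is, up to a shift,
\begin{equation}\label{pieces}
H_c^\star\Big(Q_a\cap\bigcap_vU_{\tau_v}\Big)\otimes\bigotimes_vH^\star(W_{\tau_v}),
\end{equation}
with one type $\tau_v$ for each vertex. We choose types for which \eqref{pieces} is non-zero. We claim that every edge $e=\{h,h'\}$ satisfies
\begin{equation}\label{sign}
(\epsilon_h+\epsilon_{h'})\,a_e\geq0.
\end{equation}
Suppose $a_e>0$ and $\epsilon_h=\epsilon_{h'}=-1$. The inequalities defining the $U_{\tau_v}$ then bound $\alpha_e$ only from above. By \eqref{intervals}, each line in the direction of $\alpha_e$ meets $Q_a\cap\bigcap U_{\tau_v}$ in a half-open interval or not at all. A half-open interval has no compactly supported cohomology, so \eqref{pieces} vanishes. The case $a_e<0$ and $\epsilon_h=\epsilon_{h'}=1$ is symmetric, and the claim follows.

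By Lemma~\ref{stratum}, $\deg M_{\tau_v}\geq0$ for all $v$. On the other hand,
$$\sum_v\deg M_{\tau_v}=|\mu|-(2g-2)-\sum_e(\epsilon_h+\epsilon_{h'})\,a_e.$$
Hence $|\mu|=2g-2$, equality holds in \eqref{sign}, and every $M_{\tau_v}$ has degree $0$. By Lemma~\ref{stratum} again, every $M_{\tau_v}$ is trivial. We take $o_h=-\epsilon_ha_h-1$. \qed

\section{Proof of the Theorems}

Theorem~\ref{relations} follows from Propositions~\ref{poly} and~\ref{support}. From now on, $\mu$ is as in Theorem~\ref{main}.

\subsection{The support}
For fixed integers $o_h$, condition \eqref{twisted} defines a locus in the moduli space of smooth curves attached to $v$. If non-empty, it has codimension $g_v-1$ when all $o_h$ at $v$ are non-negative, and codimension $g_v$ otherwise \cite{Po,FP}. If $\Gamma$ has an edge, some $o_h$ is negative. The locus of curves with graph $\Gamma$ satisfying \eqref{twisted} then has codimension in $\oM_{g,n}$ at least
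$$|E(\Gamma)|+\sum_v(g_v-1)+1=g.$$
There are countably many choices of the $o_h$. By Proposition~\ref{support}, the supports of $K_0$ and $K_0^\pm$ are therefore contained in the union of $\oH_g(\mu)$ with a closed set of codimension at least $g$.

It follows that the Chern characters of these complexes vanish in degrees below $g-1$. In degree $g-1$, they are combinations of the classes of the components of $\oH_g(\mu)$. The coefficient of a component is the alternating sum of the lengths of the cohomology sheaves at its generic point.

\subsection{The multiplicity}
Let $\xi$ be a generic point of $\cH_g(\mu)$ in an \'etale chart of $\cM_{g,n}$.

\begin{lemma}\label{length}
Each cohomology sheaf of $K_0$ has length at most $1$ at $\xi$. The alternating sum of the lengths is $-1$.
\end{lemma}

\paragraph{Proof.} Over smooth curves there are no edges, and $Q$ is a point. After shrinking the chart and choosing an unmarked section, the proofs of Lemmas~\ref{whole}, \ref{stratum} and~\ref{cells} apply relatively over it. They show that $K_0$ has a decreasing filtration, indexed by $d=1,2,\ldots$, with quotients
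$$W_d[1]={\rm R}\rho_\star\langle L,M\rangle\,[-2d-g+2],\qquad M=\omega^{-1}\Big(\sum\mu_ix_i\Big),$$
where $\rho$ is the projection from the relative $\Pic^d$ to the chart.

The derived pushforward of the Poincar\'e bundle is a line bundle on the zero section, placed in degree $g$ \cite[\S13]{Mu}. Hence ${\rm R}\rho_\star\langle L,M\rangle$ is locally the Koszul complex, in degrees $0,\ldots,g$, of the $g$ equations expressing that the section $M$ of the relative Jacobian is zero. The scheme cut out by these equations is nonsingular of codimension $g-1$ \cite{Po,HS}. Indeed, if $\eta$ is the differential with divisor $\sum\mu_ix_i$, the codifferential of the section is $\theta\mapsto\eta\,d(\theta/\eta)$ on $H^0(\omega)$, up to a non-zero constant, and its kernel is spanned by $\eta$.

At $\xi$, we can thus take the equations to be a regular system of parameters together with $0$. So $W_d[1]$ has cohomology of length $1$ in the two degrees
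$$2d+2g-3\qquad\text{and}\qquad2d+2g-2,$$
and no other cohomology. The spectral sequence of the filtration starts with exactly one copy of the residue field in each total degree $\geq2g-1$, which proves the first claim. A differential raises the degree by $1$ and strictly raises $d$. It can therefore only map the upper class of $W_d$ to the lower class of $W_{d+1}$. These two classes survive or vanish together, and they have opposite signs. Only finitely many such pairs survive, because $K_0$ is perfect. The remaining class has the odd degree $2g-1$. \qed

\medskip

Together with Proposition~\ref{poly}, this proves Theorem~\ref{main}(i).

\subsection{The parity}
Suppose that all $\mu_i$ are even, and let $\cH$ be a connected component of $\cH_g(\mu)$. Let $q_\mu$ be the quadratic form of the theta characteristic $\cO_C(\sum\frac{\mu_i}2x_i)$.

\begin{lemma}\label{monodromy}
The only quadratic refinement of the intersection form which is invariant under the monodromy of $\cH$ is $q_\mu$.
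\end{lemma}

\paragraph{Proof.} The difference of two invariant forms is an invariant class $u\in H^1(C,\Z/2)$. Shearing a flat cylinder gives a loop in $\cH$ whose monodromy is the Dehn twist about its core curve. Hence $u$ vanishes on all core curves.

By \cite{KZ}, $\cH$ contains a flat surface consisting of a single horizontal cylinder. Each horizontal saddle connection $s$ appears once on the top and once on the bottom of the cylinder. The segment joining the two copies of its midpoint is the core $\gamma_s$ of another cylinder. It meets $s$ once and misses the other horizontal saddle connections. A class in $\Lambda$ which is orthogonal to the horizontal core is a sum of horizontal saddle connections. If it is also orthogonal to all $\gamma_s$, it is zero. Thus the core curves span $\Lambda$, and $u=0$. \qed

\medskip

By Lemma~\ref{length}, over a dense open part of $\cH$, each cohomology sheaf of $K_0=\widetilde K_0$ is either zero or a line bundle on $\cH$. On such a line bundle, the operators $Z_\beta$ act by $(-1)^{q(\beta)}$ for a single quadratic form $q$, which is then invariant under the monodromy of the open part. Since $\cH$ is nonsingular, $q$ is invariant under the monodromy of $\cH$. By Lemma~\ref{monodromy}, $q=q_\mu$.

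At the generic point of $\cH$, all the cohomology therefore belongs to $K_0^+$ if $\cH$ is even, and to $K_0^-$ if $\cH$ is odd. By Lemma~\ref{length},
$$\ch\,K_0^\pm=-[\oH_g^\pm(\mu)]+\text{terms of degree at least }g.$$
By Proposition~\ref{poly}, the value of $\Omega_g^{r,\spin}(\mu)$ at $r=0$ begins with $[\oH^-_g(\mu)]-[\oH^+_g(\mu)]$. Combining this with part (i), we obtain Theorem~\ref{main}(ii). \qed

\begin{remark}
The polynomiality of $\ch\,\E_g^\ell(\mu)$ and $\ch\,\tE^\pm$, and the determination of their leading terms at $r=0$, hold with the same proof in the rational Chow ring. Cohomology is used only to evaluate these Chern characters as graph sums.
\end{remark}

\section{The strata over smooth curves}\label{smooth}

Over $\cM_{g,n}$, all three classes are multiples of a power of the single divisor class
$$\Theta=3\lambda_1-\frac14\sum_{i=1}^n\mu_i(\mu_i+2)\,\psi_i.$$
Let $F_0$ be the constant term of the Laurent expansion at $x=0$ of
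$$F(x)=\frac{\prod_{i=1}^n\sin((\mu_i+1)x)}{(\sin x)^{2g-2+n}}.$$

\begin{proposition}\label{interior}
In $H^\star(\cM_{g,n})$, we have
$$[\cH_g(\mu)]=F_0\cdot\frac{(\Theta/2)^{g-1}}{(g-1)!}.$$
If all $\mu_i$ are even, we also have
$$[\cH^+_g(\mu)]-[\cH^-_g(\mu)]=\frac{F_0+(-1)^g(4^g-1)}{2^g}\cdot\frac{(\Theta/2)^{g-1}}{(g-1)!}.$$
\end{proposition}

\paragraph{Proof.} Only the graph without edges contributes. The two sums restrict to $\exp(-\frac32\lambda_1+\Theta/r)$, multiplied respectively by
$$d_g(\mu)=\Big(\frac r2\Big)^{g-1}\sum_{j=1}^{r-1}F\Big(\frac{\pi j}r\Big)\quad\text{and}\quad s_g(\mu;0)=\frac{d_g(\mu)+(4^g-1)(-r/2)^{g-1}}{2^g}.$$
Since $|\mu|=2g-2$, the function $F$ is a polynomial in $1/\sin^2x$. By the residue theorem,
$$\sum_{j=1}^{r-1}F\Big(\frac{\pi j}r\Big)=rF(i\infty)-\mathop{\rm Res}_{x=0}\ r\cot(rx)F(x)\,dx.$$
This is a polynomial in $r$ with constant term $-F_0$. We now take the degree $g-1$ part at $r=0$ and apply Theorem~\ref{main}. \qed

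\begin{example}
Let $g=3$ and $\mu=(4)$. Then $F_0=95/9$ and $\Theta=3\lambda_1-6\psi_1$. The pushforward of $\Theta^2/8$ to $\cM_3$ is $36\lambda_1$. By Proposition~\ref{interior}, the classes $[\cH_3^+(4)]$ and $[\cH_3^-(4)]$ push forward to
$$72\lambda_1\qquad\text{and}\qquad308\lambda_1.$$
The first is the hyperelliptic divisor $9\lambda_1$, counted once for each of the $8$ Weierstrass points. The second is the class of the divisor of plane quartics with a hyperflex, computed in \cite{Cu}.
\end{example}

\begin{thebibliography}{MOPPZ}

\bibitem[AM]{AM} J.~E. Andersen and G. Masbaum, {\em Involutions on moduli spaces and refinements of the Verlinde formula}, Math. Ann. {\bf 314} (1999).

\bibitem[AU]{AU} J.~E. Andersen and K. Ueno, {\em Construction of the Witten-Reshetikhin-Turaev TQFT from conformal field theory}, Invent. Math. {\bf 201} (2015).

\bibitem[BHPSS]{BHPSS} Y. Bae, D. Holmes, R. Pandharipande, J. Schmitt and R. Schwarz, {\em Pixton's formula and Abel-Jacobi theory on the Picard stack}, Acta Math. {\bf 230} (2023).

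\bibitem[BK]{BK} B. Bakalov and A. Kirillov, {\em Lectures on tensor categories and modular functors}, AMS, 2001.

\bibitem[BG]{BG} P. Belkale and A. Gibney, {\em On finite generation of the section ring of the determinant of cohomology line bundle}, Trans. Amer. Math. Soc. {\bf 371} (2019).

\bibitem[BGK]{BGK} P. Belkale, A. Gibney and A. Kazanova, {\em Scaling of conformal blocks and generalized theta functions over $\oM_{g,n}$}, Math. Z. {\bf 284} (2016).

\bibitem[BHMV]{BHMV} C. Blanchet, N. Habegger, G. Masbaum and P. Vogel, {\em Topological quantum field theories derived from the Kauffman bracket}, Topology {\bf 34} (1995).

\bibitem[CSS]{CSS} M. Costantini, A. Sauvaget and J. Schmitt, {\em Integrals of $\psi$-classes on twisted double ramification cycles and spaces of differentials}, arXiv:2112.04238.

\bibitem[Cu]{Cu} F. Cukierman, {\em Families of Weierstrass points}, Duke Math. J. {\bf 58} (1989).

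\bibitem[EV]{EV} H. Esnault and E. Viehweg, {\em Logarithmic de Rham complexes and vanishing theorems}, Invent. Math. {\bf 86} (1986).

\bibitem[FP]{FP} G. Farkas and R. Pandharipande, {\em The moduli space of twisted canonical divisors}, with an appendix by F. Janda, R. Pandharipande, A. Pixton and D. Zvonkine, J. Inst. Math. Jussieu {\bf 17} (2018).

\bibitem[HPS]{HPS} D. Holmes, G. Politopoulos and A. Sauvaget, {\em DR cycles and strata of differentials with spin parity}, arXiv:2509.03650.

\bibitem[HS]{HS} D. Holmes and J. Schmitt, {\em Infinitesimal structure of the pluricanonical double ramification locus}, Compos. Math. {\bf 157} (2021).

\bibitem[JPPZ]{JPPZ} F. Janda, R. Pandharipande, A. Pixton and D. Zvonkine, {\em Double ramification cycles on the moduli spaces of curves}, Publ. Math. IH\'ES {\bf 125} (2017).

\bibitem[J]{J} D. Johnson, {\em Spin structures and quadratic forms on surfaces}, J. London Math. Soc. {\bf 22} (1980).

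\bibitem[KZ]{KZ} M. Kontsevich and A. Zorich, {\em Connected components of the moduli spaces of Abelian differentials with prescribed singularities}, Invent. Math. {\bf 153} (2003).

\bibitem[Ku]{Ku} S. Kumar, {\em Kac-Moody groups, their flag varieties and representation theory}, Birkh\"auser, 2002.

\bibitem[LS]{LS} Y. Laszlo and C. Sorger, {\em The line bundles on the moduli of parabolic $G$-bundles over curves and their sections}, Ann. Sci. \'Ecole Norm. Sup. {\bf 30} (1997).

\bibitem[Ma]{Ma} C. Manon, {\em The algebra of conformal blocks}, J. Eur. Math. Soc. {\bf 20} (2018).

\bibitem[MOPPZ]{MOPPZ} A. Marian, D. Oprea, R. Pandharipande, A. Pixton and D. Zvonkine, {\em The Chern character of the Verlinde bundle over $\oM_{g,n}$}, J. Reine Angew. Math. {\bf 732} (2017).

\bibitem[MY]{MY} H.-B. Moon and S.-B. Yoo, {\em Finite generation of the algebra of type A conformal blocks via birational geometry}, I and II, arXiv:1709.00519 and arXiv:1810.13136.

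\bibitem[Mu]{Mu} D. Mumford, {\em Abelian varieties}, Oxford University Press, 1970.

\bibitem[PPZ]{PPZ} R. Pandharipande, A. Pixton and D. Zvonkine, {\em Tautological relations via $r$-spin structures}, J. Algebraic Geom. {\bf 28} (2019).

\bibitem[Pa]{Pa} C. Pauly, {\em Espaces de modules de fibr\'es paraboliques et blocs conformes}, Duke Math. J. {\bf 84} (1996).

\bibitem[Po]{Po} A. Polishchuk, {\em Moduli spaces of curves with effective $r$-spin structures}, Contemp. Math. {\bf 403} (2006).

\bibitem[S]{S} A. Sauvaget, {\em Cohomology classes of strata of differentials}, Geom. Topol. {\bf 23} (2019).

\bibitem[T1]{T1} C. Teleman, {\em Borel-Weil-Bott theory on the moduli stack of $G$-bundles over a curve}, Invent. Math. {\bf 134} (1998).

\bibitem[T2]{T2} C. Teleman, {\em The quantization conjecture revisited}, Ann. of Math. {\bf 152} (2000).

\bibitem[TUY]{TUY} A. Tsuchiya, K. Ueno and Y. Yamada, {\em Conformal field theory on universal family of stable curves with gauge symmetries}, Adv. Stud. Pure Math. {\bf 19} (1989).

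\bibitem[W]{W} Y.~M. Wong, {\em An algorithm to compute the fundamental classes of spin components of strata of differentials}, arXiv:2211.16061.

\end{thebibliography}

\end{document}
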